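\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}

\title{The Torelli theorem for quartic threefolds}
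\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every smooth complex quartic threefold is determined by its
principally polarized intermediate Jacobian.
\end{abstract}
\maketitle

\section*{Introduction}

Clemens and Griffiths \cite{CG} proved that a smooth cubic threefold is
determined by its intermediate Jacobian. For a smooth quartic $V\subset\PP^4$,
the intermediate Jacobian $J(V)$ is a principally polarized abelian variety of
dimension $30$. We prove that two smooth quartics with isomorphic polarized
intermediate Jacobians are projectively equivalent. Thus the period map from the
$45$-dimensional moduli space of smooth quartic threefolds to $\mathcal A_{30}$
is injective.

This map is unramified by the infinitesimal Torelli theorem of Griffiths.
Donagi \cite{D}, extending the method of Carlson--Griffiths \cite{CaG}, showed
that it is generically injective. Voisin (\cite{V}, Theorem 4.1) recently
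observed that a very general quartic is even determined by the isogeny class
of $J(V)$. These arguments recover $V$ from the tangent space to the period
image, so they do not exclude that two branches of the image meet. The theorem
of Huybrechts--Rennemo \cite{HR} holds for all smooth quartics, but it starts
from a subcategory of the derived category of $V$.

We recover the tangent space from the singularities of the theta divisor
$\Theta$. The models are the work of Andreotti--Mayer \cite{AM} on the heat
equation, and the theorem of Mumford and Beauville \cite{B1} on the triple point
of the theta divisor of a cubic threefold. We show that every determinantal
hyperplane section of $V$ gives a point of multiplicity $5$ on $\Theta$, whose
tangent cone is a symmetric determinant. We do not determine the whole singular
locus of $\Theta$, so an isomorphism $J(V)\simeq J(V')$ is not known in advance
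to respect these points. Instead, we prove a differential equation, with
coefficients coming from $V$, which holds for \emph{all} the tangent cones of
$\Theta$, and we apply it to the tangent cones coming from $V'$.

The equation is obtained on the family of intermediate Jacobians of the
quartics containing a fixed hyperplane section of $V$. This family is a
Lagrangian fibration by Iliev--Manivel \cite{IM} and Markushevich \cite{M};
we use the description of its symplectic form by periods given in \cite{M},
which rests on \cite{DM}. We find that the relative theta divisor has square
$-2$ for the analogue of the Beauville--Bogomolov form. For hyperplane sections
of a cubic fourfold, the same value was found by Sacc\`a \cite{S1}. In our case
it forces the characteristic curves of $\Theta$ to project into lines of
$\PP^{15}$.

Sections \ref{JR} and \ref{TD} contain preliminaries on the Jacobian ring and on
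theta divisors. The differential equation is proved in Sect. \ref{CC}. We
construct the points of multiplicity $5$ in Sect. \ref{DS} and \ref{DQ}, and we
show in Sect. \ref{NL} that every smooth quartic has enough of them. The Torelli
theorem is proved in Sect. \ref{TT}.

\section{Jacobian ring}\label{JR}

Let $U$ be the space of linear forms on $\CC^5$, let $V=\{F=0\}$ be a smooth
quartic, and put $g=30$. We write $h$ for the hyperplane class. The partial
derivatives of $F$ generate an ideal $I$, and $R=\Sym U/I$ is a complete
intersection with socle $R_{10}\simeq\CC$. The spaces $R_1,R_2,R_3$ have
dimensions $5,15,30$. If $\Omega$ generates $H^0(K_{\PP^4}(5))$, the map
$a\mapsto\Res (a\Omega/F^2)$ identifies $R_3$ with $H^{2,1}(V)$, the cotangent
space of $J(V)=H^{2,1}(V)^*/H_3(V,\ZZ)$. By \cite{CaG}, the derivative of the
period map in a direction $\dot F\in\Sym^4U$ is the bilinear form
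$(a,b)\mapsto \dot Fab\in R_{10}$, up to a nonzero constant. For $t\in U$ we
define a cubic form on $R_3$ by
$$
Y_t(a,b,c)=tabc\in R_{10}.
$$
For a second quartic $V'$ we use the notation $U',I',R',Y'_t$.

\begin{lemma}\label{polar}
The $\ell\in\PP(U)$ for which the multiplication $\ell:R_2\to R_3$ is not
injective form a set of dimension at most $1$.
\end{lemma}

\begin{proof}
These $\ell$ are the linear factors of the cubics in $\PP(I_3)$. Take a
$d$-dimensional family of reducible cubics in $\PP(I_3)$. Its affine tangent
space at a general member $\ell Q$ is a $(d+1)$-dimensional subspace of $I_3$
vanishing on $\{\ell=Q=0\}$, a set of dimension at least $2$. As $I_3$ has no
base point, $5-(d+1)\ge3$.
\end{proof}

The next lemma is a form of Donagi's variational Torelli theorem.

\begin{lemma}\label{donagi}
Let $\varphi:R_3\to R'_3$ be a linear isomorphism such that every $Y_t$ is the
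pullback of some $Y'_{t'}$. Then $V$ and $V'$ are projectively equivalent.
\end{lemma}

\begin{proof}
The map $t\mapsto t'$ is an isomorphism, by which we identify $U$ and $U'$.
By duality, $\sum t_ia_i=0$ in $R_4$ if and only if $\sum t_i\varphi(a_i)=0$
in $R'_4$. For $k=1,2$, a linear map $L:U\to R'_{k+1}$ satisfying $sL(t)=tL(s)$
is the multiplication by a unique element of $R'_k$. Indeed, the obstruction
lies in the Koszul homology $\operatorname{Tor}_4^{\Sym U}(R',\CC)_{k+5}$, and
$\operatorname{Tor}_4$ is concentrated in degree $12$.

Applying this twice, we get linear maps $\psi,\gamma$ with
$\varphi(tQ)=t\psi(Q)$ and $\psi(tx)=t\gamma(x)$, for $Q\in\Sym^2U$ and $x\in U$.
The equality $t\gamma(x)=x\gamma(t)$ holds in $R'_2=\Sym^2U$, so $\gamma$ is a
scalar. Hence $\varphi$ is induced by a nonzero scalar on $\Sym^3U$, and $I=I'$.
Forms with the same Jacobian ideal are projectively equivalent
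(\cite{D}, Proposition 1.1).
\end{proof}

\section{Theta divisors in families}\label{TD}

The theta functions $\theta[q](z,\tau)$ with half-integral characteristics are
indexed by the quadratic forms $q$ on $H_3(V,\ZZ/2)$ refining the intersection
form. Let $X(V)$ be the set of pairs $(q,z)$, $z\in J(V)$, modulo the relation
$$
(q+\langle\gamma,\cdot\rangle,\ z)\sim(q,\ z+\gamma/2),\qquad \gamma\in H_3(V,\ZZ).
$$
It is a torsor under $J(V)$ with a canonical theta divisor
$\Theta=\{\theta[q](z)=0\}$. Multiplication of $z$ by an odd integer is well
defined on $X(V)$, and so is the doubling map $X(V)\to J(V)$, $(q,z)\mapsto2z$.

Let $T$ be a smooth variety parametrizing quartics which are smooth or have one
node, transversally to the discriminant $\Delta\subset T$. The $X(V)$ extend to a
projective family $X\to T$ with smooth total space. We recall its local
structure from \cite{Mu}; see \cite{A} for the formulation with torsors. Near a
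point of $\Delta$, choose a symplectic basis $\alpha_i,\beta_i$ in which
$\alpha_1$ is the vanishing cycle $\delta$. Let $\omega_i=dz_i$ be the normalized
differentials. They form a frame of the extended Hodge bundle $\cE$, and we put
$\lambda=\det\cE$. The function $s=e^{2\pi i\tau_{11}}$ is an equation of
$\Delta$, and the other $\tau_{ij}$ are holomorphic. A form $q$ is invariant
under the local monodromy when $q(\delta)=1$. For such a $q$, with
$w=e^{2\pi iz_1}$, the closure of $\Theta$ is defined by
\begin{equation}\label{fj}
\tilde\theta=s^{-1/8}\theta[q]=\sum_{n\in\ZZ+1/2}s^{(4n^2-1)/8}\,w^n\,\theta_n ,
\end{equation}
where the $\theta_n$ are nonzero theta functions of $z_2,\dots,z_g$. A singular
fiber is a $\PP^1$-bundle over an abelian variety with two sections glued
together, and $\Theta$ has degree $1$ on each $\PP^1$. We denote by
$\Sigma\subset X$ the union of the double loci. It has local equations $u=v=0$,
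where $u=w$ and $uv=s$, and it is not contained in $\Theta$.

\begin{lemma}\label{hodge}
The residue map extends to an isomorphism of $\Sym^3U/I_3$ with the fiber of
$\cE$ at every one-nodal quartic. On a Lefschetz pencil, $\deg\lambda=65$.
\end{lemma}

\begin{proof}
The $\alpha_i$-periods of $\Res(a\Omega/F^2)$ are holomorphic across $\Delta$.
On a Lefschetz pencil we thus get a generically bijective map $\cR(2)\to\cE$,
where $\cR=\coker(\cO(-1)^5\to\cO^{35})$. Here $\deg\cR(2)=65$. The total space
$\cV$ of the pencil is the blowup of $\PP^4$ in a surface of type $(4,4)$, so
$h^{3,1}(\cV)=35$. By \cite{Z}, $H^0(\PP^1,\cE\otimes K_{\PP^1})$ is the
$(3,1)$-part of the summand $H^1(\PP^1,j_*H^3)$ of $H^4(\cV)$, where $j$ is the
inclusion of the smooth locus. Riemann--Roch gives $\deg\cE-30\le35$. Hence
$\cR(2)=\cE$. The locus where the residue map degenerates is a divisor missing
the general pencil, so it is empty.
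\end{proof}

\begin{lemma}\label{degree}
Let $\cV\to\PP^1$ be a Lefschetz pencil and $Z$ a codimension $2$ cycle on $\cV$
of degree $0$ on the fibers. Let $\nu$ be a section of $X\to\PP^1$ which avoids
$\Sigma$ and whose double is the Abel--Jacobi image of $Z$. Then
$$
8\deg\nu^*\cO(\Theta)=|Z^2|-145 .
$$
\end{lemma}

\begin{proof}
Let $\cL$ be the restriction of the Poincar\'e bundle to the diagonal, a line
bundle on the semiabelian family of intermediate Jacobians. By the
transformation law of theta functions, $\theta[q]^8$ is a section of the product
of $\lambda^4$ with the pullback of $\cL$ by the doubling map. By \eqref{fj} its
divisor is $8\Theta+\Delta$. The pencil has $405$ singular members, so
$$
8\deg\nu^*\cO(\Theta)=\deg(2\nu)^*\cL+4\cdot65-405 .
$$
The first term on the right is the N\'eron--Tate height of $2\nu$, the integral
of the pullback of the invariant curvature form of $\cL$. Up to sign, it is the
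square of the class of $2\nu$ in $H^1(\PP^1,j_*H^3)$, and this class is the
component of $[Z]$ in that summand \cite{Z}. The remaining component of $[Z]$ is
a multiple of the class of a hyperplane section of a fiber, which has square
zero.
\end{proof}

\section{Characteristic curves}\label{CC}

Choose $t\in U$ such that $S=V\cap\{t=0\}$ is smooth and $t:R_2\to R_3$ is
injective. Take coordinates $x_1,\dots,x_4,t$, let $f(x)$ be the equation of $S$,
and fix a complement $N\simeq\CC^{16}$ to the partial derivatives of $f$ among the
cubics in $x$. A unique substitution $x_i\mapsto x_i+c_it$ brings any quartic
restricting to $f$ to the form
$$
F=f+tf_3+t^2f_2+t^3f_1+t^4f_0,\qquad f_3\in N .
$$
Dividing by the scalings of $t$, we get the weighted projective space
$\overline B=\PP(1^{16},2^{10},3^4,4)$ of dimension $g$. Its discriminant
$\Delta$ is reduced and irreducible, and the general singular member has one
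node, since cubics separate any two first order neighborhoods of points. Let
$B\subset\overline B$ be the locus where $f_3\ne0$ and the quartic is smooth or
one-nodal, and put $B^0=B\setminus\Delta$. Then $B$ is smooth, its complement
has codimension at least $2$, and $V$ defines a point of $B^0$.

Letting $a$ correspond to the deformation $\dot F=-ta$, we identify $T_bB$ with
$R_3$. The differential of $\rho=[f_3]:B\to\PP^{15}$ is then the projection
$R_3\to R_3/tR_2$. Lemma \ref{hodge} gives $\cE\simeq T_B$. The discriminant of
quartics has degree $405$, and hence weight $405\cdot4/5$ under the scalings of
$t$. So
\begin{equation}\label{numbers}
\lambda=\cO_B(52),\qquad \cO_B(\Delta)=\cO_B(324).
\end{equation}
Let $\pi:X\to B$ be the family of Sect. \ref{TD}, and put $X^0=\pi^{-1}(B^0)$.

We recall the symplectic structure of \cite{M}. The logarithmic form
$\Omega_b=\Res(\Omega/tF)$ on $V_b$ has constant residue along $S$. Its
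Gauss--Manin derivative in the direction $a$ is
$\Res(a\Omega/F^2)\in H^{2,1}(V_b)$. Let $a_i,b_i$ be its periods over lifts of
$\alpha_i,\beta_i$ to $V_b\setminus S$. The $a_i$ are local coordinates on $B$,
the vector $\partial/\partial a_i$ corresponds to $\omega_i$, and
$db_i=\sum\tau_{ij}da_j$. Up to a common nonzero factor,
\begin{equation}\label{cubic}
c_{jkl}:=\partial\tau_{kl}/\partial a_j=Y_t(\omega_j,\omega_k,\omega_l).
\end{equation}
Write $z=\xi+\tau\xi'$ with $\xi,\xi'$ real. The symplectic form is
\begin{equation}\label{sigma}
\sigma=\sum da_i\wedge dz_i=\sum (da_i\wedge d\xi_i+db_i\wedge d\xi'_i).
\end{equation}
It is invariant under translations by half-periods, so it is defined on $X^0$.
Near $\Delta$ the $a_i$ are still coordinates, by Lemma \ref{hodge}, and $a_1$
is a unit times $s=uv$. Since $ds\wedge d\log w=dv\wedge du$, the form $\sigma$ is
symplectic on all of $X$.

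For a subvariety $Z\subset X$ of codimension $2$, put
$\vol(Z)=\int_Z(\sigma\wedge\bar\sigma)^{g-1}\ge0$.

\begin{lemma}\label{volume}
This integral is finite and defines a homomorphism $CH^2(X)\to\mathbb R$. It
vanishes if $\pi(Z)$ has codimension at least $2$.
\end{lemma}

\begin{proof}
Let $\pi:\overline X\to\overline B$ be a smooth projective compactification.
We first extend $\sigma$ to $\overline X$. The part of $H^2(X^0)$ on which $-1$
acts by $-1$ is $H^1(B^0,R^1\pi_*\QQ)$. The sequences
$$
0\to H^3(V_b)\to H^3(V_b\setminus S)\to H^2(S)_{\rm prim}(-1)\to0
$$
therefore give a connecting map $H^2(S)_{\rm prim}\to H^2(X^0)$. It is a morphism
of mixed Hodge structures \cite{Sa}, and by \eqref{sigma} it sends a holomorphic
$2$-form of $S$ to $[\sigma]$. As $W_2H^2(X^0)$ is the image of
$H^2(\overline X)$, some holomorphic form $\sigma'$ on $\overline X$ has class
$[\sigma]$ on $X^0$.

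A holomorphic form on a smooth projective variety is zero if its class vanishes
on a dense Zariski open set. Hence $\sigma'$ is anti-invariant under $-1$, and
$\sigma-\sigma'$ vanishes on the preimage of a general complete curve in $B$.
Thus $\sigma-\sigma'$ is pulled back from $B^0$. Being anti-invariant, it is zero.

The divisor of $\sigma^g$ on $\overline X$ lies over $\overline B\setminus B$.
As in \cite{S2}, \cite{LLX}, the minimal model program over $\overline B$
contracts it (\cite{Bi}, Theorem 1.8), giving a terminal model with trivial
canonical bundle. Consequently
$R^2\pi_*\cO_{\overline X}\simeq R^2\pi_*K_{\overline X}$, and this sheaf is
torsion free \cite{K}. We now follow Matsushita \cite{Ma}. The section of
$R^2\pi_*\cO_{\overline X}$ defined by $\bar\sigma$ is generically zero, hence
zero. So $\bar\sigma$, and with it $\sigma$, pulls back to zero on a resolution
of any subvariety of any fiber.

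It follows that $\sigma$ has rank at most $2\dim\pi(Z)$ on a subvariety
$Z\subset\overline X$. In particular $\sigma^{g-1}|_Z=0$ if $\dim\pi(Z)\le g-2$.
The homomorphism $\vol$ on $CH^2(\overline X)$ thus kills the cycles supported
outside $X$, and descends to $CH^2(X)$.
\end{proof}

For divisors on $X$ we write $(D,D')=\vol(D\cdot D')$. Let $\eta$ be the class of
$\pi^*\cO_B(1)$. By the lemma, $(\eta,\eta)=0$.

\begin{lemma}\label{square}
We have $(\Theta,\eta)>0$ and $(\Theta,\Theta)=-2(\Theta,\eta)$.
\end{lemma}

\begin{proof}
The normalization of $\pi^{-1}(\Delta)$ is a $\PP^1$-bundle over a variety
$\Sigma'$, to which $\sigma$ descends. The divisor $\Theta$ has degree $1$ over
$\Sigma'$, and the preimage of $\Sigma$ has degree $2$ over both $\Sigma$ and
$\Sigma'$. As $\sigma$ is nondegenerate on $\Sigma$, \eqref{numbers} gives
$$
324(\Theta,\eta)=\vol(\Sigma)>0 .
$$

Let $p:\tilde X\to X$ be the normalized blowup of the ideal given along $\Sigma$
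by $(u^3,uv,v^3)$. This ideal has multiplicity $6$. So the Cartier divisor $E$
which it defines on $\tilde X$ satisfies $p_*E=0$ and $p_*(E^2)=-6\Sigma$.
Locally $E=3(E_1+E_2)$, where $(u,v)$ has orders $(1,2)$ along $E_1$ and $(2,1)$
along $E_2$. Multiplication by $3$ is given by $w\mapsto w^3$, and becomes a
morphism $m:\tilde X\to X$ of degree $9^g$ with $m^*\sigma=3p^*\sigma$. Hence
$$
\vol\bigl(p_*((m^*\Theta)^2)\bigr)=9^g\cdot9^{1-g}(\Theta,\Theta)=9(\Theta,\Theta).
$$

Up to roots of unity, the functions $\tilde\theta(3z)/\tilde\theta(z)^9
=s\,\theta[q](3z)/\theta[q](z)^9$ form a rational section of
$\lambda^{-4}(\Delta)$, a bundle of class $116\eta$. By \eqref{fj}, this section
has order $-\frac32+\frac92=3$ along $E_1$, the same order along $E_2$ by
symmetry, and order $0$ along the strict transform of $\pi^{-1}(\Delta)$.
Therefore $m^*\Theta\sim_\QQ p^*(9\Theta+116\eta)-E$. Squaring, we obtain
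$$
9(\Theta,\Theta)=81(\Theta,\Theta)+(18\cdot116-6\cdot324)(\Theta,\eta)
=81(\Theta,\Theta)+144(\Theta,\eta).\qedhere
$$
\end{proof}

By the \emph{leading form} of a function at a point we mean the first nonzero
homogeneous term of its Taylor series. For a function $P$ on an open set of
$R_3^*$, we denote the derivatives in the $z_i$ by subscripts, and define two
functions with values in $R_3$:
$$
dP=\sum P_i\,\omega_i,\qquad
\cD_tP=\sum c_{jkl}\,(P_jP_{ikl}-P_{ij}P_{kl})\,\omega_i .
$$

\begin{proposition}\label{pde}
Let $P$ be the leading form of an equation of $\Theta\subset X(V)$ at any
singular point. Then
\begin{equation}\label{eqP}
dP\wedge\cD_tP\equiv0\pmod P
\end{equation}
as a polynomial with values in $\bigwedge^2(R_3/tR_2)$.
\end{proposition}

\begin{proof}
The vanishing cycles of the family over $B$ are conjugate and span $H_3(V,\QQ)$,
so the monodromy is irreducible. It therefore permutes transitively the
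indecomposable factors of the general polarized fiber, and $\Theta\subset X$ is
irreducible.

Let $\theta$ be a local equation of $\Theta$. Its Hamiltonian vector field
$\mathbf v$ is tangent to $\Theta$, and multiplying $\theta$ by a unit multiplies
$\mathbf v|_\Theta$ by the same unit. So for linear forms $y_0,y_1,y_2$ on
$\PP^{15}$, the Wronskian $\det(\mathbf v^iy_j)_{0\le i,j\le2}$ is a global
section of $\cO_\Theta(3\Theta+3\eta)$. If it were nonzero, its divisor would be
an effective cycle of volume $(\Theta,3\Theta+3\eta)$, which is negative by
Lemma \ref{square}. So all these Wronskians vanish. In affine coordinates $y$ on
$\PP^{15}$, this says that $\mathbf vy\wedge\mathbf v^2y=0$ on $\Theta$.

Now take $\theta=\theta[q]$, so that
$\mathbf v=\sum(\theta_i\,\partial_{a_i}-\partial_{a_i}\theta\,\partial_{z_i})$.
The heat equation reads $4\pi i\,\partial_{a_j}\theta=\sum c_{jkl}\theta_{kl}$.
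It gives $\mathbf va=d\theta$ and $4\pi i\,\mathbf v^2a=\cD_t\theta$. By the chain
rule there is a quadratic map $Q:R_3\to R_3/tR_2$ such that
$$
d\theta\wedge\bigl(\cD_t\theta+Q(d\theta)\bigr)=0\quad\mbox{in }
{\textstyle\bigwedge^2}(R_3/tR_2)
$$
on the theta divisor of $X(V)$. That divisor is reduced, so the left side is
divisible by $\theta$. If $\deg P=n$, the left side has order at least $3n-5$,
and its term of degree $3n-5$ is $dP\wedge\cD_tP$.
\end{proof}

\begin{corollary}\label{quadric}
Let $P$ be as above. Suppose that the leading form of $P$ at some point of
$R_3^*$ is proportional to $ac-b^2$, where $a,b,c\in R_3$ are linearly
independent modulo $tR_2$. Then $Y_t(a,c,e)=Y_t(b,b,e)$ for all
$e\in W=\langle a,b,c\rangle$.
\end{corollary}

\begin{proof}
Equation \eqref{eqP} has constant coefficients, so it passes to the leading form
$Q=ac-b^2$. The vector $\cD_tQ=-\sum c_{jkl}Q_{ij}Q_{kl}\,\omega_i$ is a constant
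element of $W$. Thus $dQ\wedge\cD_tQ$ is linear and divisible by $Q$, so it is
zero. The values of $dQ$ span $W$, which injects into $R_3/tR_2$, so $\cD_tQ=0$.
This means that the vector $(\sum_{k,l}c_{jkl}Q_{kl})_j\in R_3^*$ lies in the
kernel $W^\perp$ of $Q$. By \eqref{cubic}, this is the assertion.
\end{proof}

\section{Determinantal sections}\label{DS}

Let $S$ be a smooth hyperplane section of $V$ and $\kappa\in\Pic S$ a class with
$\kappa\cdot h=6$. We attach to it a point $\nu\in X(V)$.

The affine threefold $V\setminus S$ is diffeomorphic to the Milnor fiber of the
cone over $S$. So $H_3(V\setminus S,\ZZ)$ has a basis of vanishing cycles whose
transvections generate the monodromy group of the family with $S$ fixed. There is
therefore a unique quadratic refinement $q_0$ of the intersection form on
$H_3(V\setminus S,\ZZ/2)$ which takes the value $1$ on every vanishing cycle. By
uniqueness, $q_0$ is invariant under the monodromy of all pairs $(V,S)$. The
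kernel of the surjection $H_3(V\setminus S)\to H_3(V)$ consists of the tubes over
classes $a\in H_2(S)$.

\begin{lemma}
The value of $q_0$ on the tube over $a$ is $a\cdot h \bmod 2$.
\end{lemma}

\begin{proof}
Tubes lie in the radical of the intersection form, so this value is
$a\cdot\epsilon$ for a monodromy invariant class $\epsilon\in H^2(S,\ZZ/2)$. Such
a class is orthogonal to the vanishing cycles of $S$, which generate $h^\perp$.
So $\epsilon$ is $0$ or $h$. If $\epsilon=0$, then $q_0$ descends to an invariant
form on $H_3(V,\ZZ/2)$. This is impossible, because the monodromy group of
quartic threefolds is the full symplectic group \cite{B2}.
\end{proof}

Choose $\Gamma\in H_3(V,S;\ZZ)$ with $\partial\Gamma=2\kappa-3h$. By the lemma,
$q_\Gamma(x)=q_0(x)+\Gamma\cdot x$ descends to $H_3(V,\ZZ/2)$. Represent $\Gamma$
by a chain whose boundary is an algebraic cycle on $S$, and put
$$
\nu=\Bigl(q_\Gamma,\ \tfrac12\int_\Gamma\Bigr)\in X(V).
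$$
This point does not depend on $\Gamma$, and its double is the Abel--Jacobi image
of $2\kappa-3h$.

Fix $\ell\in U\setminus\{0\}$. Let $\Af$ be the vector space of pairs $(M,A)$,
where $M$ is a $4\times4$ matrix with entries in $U$ and $A\in\Sym^3U$. Put
$$
F=\det M+\ell A,\qquad S=\{\ell=\det M=0\}.
$$
When $S$ is smooth, $\coker(M:\cO_S(-1)^4\to\cO_S^4)$ is a line bundle whose
class $\kappa$ satisfies $\kappa\cdot h=6$ and $\kappa^2=4$. Let $\Af^0$ be the
locus where $V$ is smooth. Let $\Af^1$ be its union with the locus where $S$ is
smooth and $V$ is one-nodal.

The complement of $\Af^1$ has codimension at least $2$. Indeed, if $S$ has
isolated singularities then $V$ is smooth for general $A$. Otherwise the
discriminants of the sections of $S$ by the four coordinate planes all vanish,
and these four polynomials in $M$ have no common factor, since no coefficient of
$M$ occurs in all of them.

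The points $\nu$ extend to an algebraic section of $X\to\Af^1$ avoiding $\Sigma$.
Over $\Af^0$ this holds because a rational section of an abelian scheme over a
smooth base is regular, and the doubling map is finite and \'etale. Near a nodal
quartic we choose $\Gamma$ with $\Gamma\cdot\delta=0$. Then $q_\Gamma(\delta)=1$,
and $\Gamma$ can be moved away from the node, so that the $\int_\Gamma\omega_i$
are holomorphic.

For a basis $u_1,\dots,u_5$ of $U$, define a quintic form on $(\Sym^3U)^*$ by
$$
P_\ell(z)=\det\bigl(z(\ell u_iu_j)\bigr)_{1\le i,j\le5}.
$$

\begin{proposition}\label{lower}
Let $m$ be the multiplicity of $\Theta\subset X(V)$ at $\nu$ for general $(M,A)$.
Then $m\ge5$. If $m=5$, then one of the two forms $P_\ell(z)$, $z(\ell^3)^5$ has
the following property: at every point of $\Af^0$, its restriction to $R_3^*$ is
the term of degree $5$ of an equation of $\Theta$ at $\nu$, up to a nonzero
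factor.
\end{proposition}

\begin{proof}
Let $\cR$ be the bundle on $\Af^1$ with fibers $\Sym^3U/I_3$, and put
$\cN=\nu^*\cO(\Theta)$. By Lemma \ref{hodge}, the Taylor terms of degree $m$
along the fibers form a nonzero section of $\Sym^m\cR\otimes\cN$. The bundle
$\cN$ is trivial, and a trivialization is unique up to a constant. We thus get a
section $\Phi$ of $\Sym^m\cR$. It is semi-invariant under the stabilizer of
$\ell$ in $GL(U)$, and under $GL_4$ acting by
$(M,A)\mapsto(\gamma M,\det\gamma\cdot A)$.

The section $\Phi$ lifts to a polynomial map $\Af\to\Sym^m(\Sym^3U)$. To see
this, note that $A\mapsto\partial_p(\ell A)$ has rank at least $15$ for every
$p\in\PP^4$. So the partial derivatives of $F$ are independent outside a subset of
$\Af$ of codimension at least $11$. On the complement, $\Phi$ extends by Hartogs'
theorem, $\Sym^m\cR$ has a Koszul resolution of length at most $5$ by trivial
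bundles, and $H^i(\cO)=0$ for $1\le i\le5$.

We compute the weight of $\Phi$ under $GL_4$. Fix general values of the first
three rows of $M$. They drop rank on a smooth curve $C\subset\{\ell=0\}$ of degree
$6$ and genus $3$, which represents $\kappa$. Let the last row and $A$ vary in a
general $2$-dimensional vector space. We get a Lefschetz pencil
$\cV\subset\PP^4\times\PP^1$ of quartics containing $C$ and smooth along it. On
the surface $C\times\PP^1$, the class $y$ of $\cO(4,1)$ satisfies $y^2=48$ and
$y\cdot c_1(N_{C/\PP^4})=34$. The normal bundle of this surface in $\cV$ is the
kernel of the surjection $N_{C/\PP^4}\to\cO(4,1)$, so its second Chern number is
$48-34=14$. On $\cV$ we also have $h^4=1$ and $h^2\cdot[C\times\PP^1]=0$. Hence
$Z=2[C\times\PP^1]-3h^2$ has square $56+9=65$, and Lemma \ref{degree} gives
$$
\deg\nu^*\cO(\Theta)=-10 .
$$
As $\cE=\cR(2)$ on the pencil, $\Phi$ transforms under $GL_4$ by $\det^{2m-10}$.
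In particular $\Phi(\mu M,\mu^4A)=\mu^{4(2m-10)}\Phi(M,A)$. Since $\Phi$ is a
nonzero polynomial, $m\ge5$.

Suppose $m=5$. Then $\Phi$ has a unique constant lift in $\Sym^5(\Sym^3U)$. It is
semi-invariant under the stabilizer of $\ell$, so in a basis
$\ell,x_1,\dots,x_4$ it is a highest weight vector of weight $(15-4b,b,b,b,b)$
with $0\le b\le3$. If $b=0$, it is a multiple of $z(\ell^3)^5$. The case $b=3$
does not occur, since the only $SL(U)$-invariant in $(\Sym^3U)^{\otimes5}$ is the
cube of the bracket, which is alternating.

For $b=1,2$, use the substitutions $x_i\mapsto x_i+c_i\ell$ to bring a general
$z$ to the slice $z(\ell^2x_i)=0$. There $\Phi$ is a polynomial in $z(\ell^3)$ and
in $SL_4$-invariants of the quadric $z(\ell x_ix_j)$ and the cubic
$z(x_ix_jx_k)$. An invariant of bidegree $(i,j)$ occurring in $\Phi$ has
$2i+3j=4b$. Also $i+j\ge4$, because a nonzero bracket involves four different
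symmetric tensors. The only solution is $b=2$, $(i,j)=(4,0)$. On the slice,
$\Phi$ is then a multiple of $z(\ell^3)\det(z(\ell x_ix_j))$, so $\Phi$ is a
multiple of $P_\ell$.
\end{proof}

\section{Degeneration to two quadrics}\label{DQ}

We now bound the multiplicity from above.

\begin{lemma}\label{upper}
There is a family $(M_s,A_s)\in\Af^0$, $0<|s|\ll1$, along which suitable
equations of $\Theta$ at $\nu$, in suitable linear coordinates, converge to a
function whose leading form is a reduced quintic.
\end{lemma}

\begin{proof}
Take general $2\times2$ matrices $M_1,M_2,N,N'$ with entries in $U$, and general
quadrics $Q_i\equiv\det M_i\pmod\ell$. Write $Q_1Q_2=\det M_1\det M_2+\ell A_0$,
and put
$$
M_s=\begin{pmatrix}M_1&N\\ sN'&M_2\end{pmatrix},\qquad A_s=A_0+sA,
$$
with $A$ general. Then
$$
F_s=Q_1Q_2+sG+O(s^2),\qquad
G=\ell A-\operatorname{tr}(\adj(M_1)N\adj(M_2)N').
$$
Let $D=\{Q_1=Q_2=0\}$, a smooth del Pezzo surface of degree $4$. It contains the
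smooth elliptic curve $E=D\cap\{\ell=0\}$ and the smooth curve $C=D\cap\{G=0\}$,
which has genus $25$ and canonical class $3h$.

On $E$, the cokernel of $M_i$ is a line bundle $r_i$ of degree $2$, and its
kernel is $r_i(-2)$. The lines spanned by the divisors of $r_i$ sweep out the
quadric surface $\{\ell=\det M_i=0\}$, so $r_1\not\simeq r_2$. Let $b,b'$ be the
zero divisors on $E$ of $N:\ker M_2\to\coker M_1$ and $N':\ker M_1\to\coker M_2$.
They have degree $8$, their sum is the set $C\cap E$ of $16$ distinct points, and
\begin{equation}\label{b}
b\sim2h+r_1-r_2\not\sim2h\quad\mbox{on }E .
\end{equation}

\emph{The limit of $J(V_s)$.} Blow up the total space along $\{s=Q_1=0\}$. This
small resolution is a semistable family $\cV$ with central fiber
$\tilde Q_1\cup_DQ_2$, where $\tilde Q_1$ is the blowup of the first quadric in
$C$. Let $\Lambda=h^\perp\subset\Pic D$. The sequence of vanishing cycles
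$$
H^3(\tilde Q_1\cup Q_2,\ZZ)\to H^3(V_s,\ZZ)\to H^2(D,\ZZ)\to
H^4(\tilde Q_1,\ZZ)\oplus H^4(Q_2,\ZZ)
$$
shows that $J(V_s)$ degenerates to an extension of the principally polarized
variety $J(\tilde Q_1)=J(C)$ by a torus with character lattice $\Lambda$. The
class of the extension is the Abel--Jacobi map $\Lambda\to J(\tilde Q_1)$, see
\cite{C}. The Abel--Jacobi image of a $1$-cycle on $\tilde Q_1$ is obtained by
intersecting it with the exceptional divisor and projecting to $C$. So this map
is $v\mapsto v|_C$, up to sign.

\emph{The limit of $2\nu$.} The surfaces $S_s$ form a smooth threefold
$\cS\subset\cV$, with one exceptional curve over each point of $b+b'$. At a point
of $b'$ the matrix $M_0$ has rank $3$, and $\coker M_s$ is invertible. At a point
of $b$, it is presented by a $2\times2$ matrix whose entries are local
coordinates on $\PP^3\times\CC$, with $Q_1,Q_2$ on the diagonal and $s$ below it,
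up to units and multiples of $s$. So $\kappa$ extends to a line bundle on $\cS$
which has degree $0$ on the curves over $b'$, and the same degree $\pm1$ on all
the curves over $b$.

Push $2\kappa-3h$ forward to $\cV$. By adding a rational combination of surfaces
in the central fiber, we make it homologically trivial on both components. The
hyperplane sections of the two quadrics and the exceptional divisor suffice for
this, and each of them contributes a multiple of $h$ to $\Pic C$. The
Abel--Jacobi image of the resulting cycle in $J(C)\otimes\QQ$ has degree $0$, so
it is $\pm(2b-h)=\pm(b-b')$. The Abel--Jacobi map of such a cycle commutes with
specialization \cite{GGK}. Hence, modulo a rational period, $\frac12\int_\Gamma$
is a vector $\zeta(s)$ holomorphic at $s=0$, and the image of $\zeta(0)$ in
$J(C)\otimes\QQ$ is $\pm\frac12(b-b')$.

\emph{The limit of the theta function.} Choose a symplectic basis adapted to the
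degeneration, and write $z=(z',z'')\in\CC^5\times\CC^{25}$. An equation of $\Theta$
at $\nu$ is a theta function with rational characteristics, evaluated at
$\zeta(s)+z$. Its Fourier series in $z'$ has the form
\begin{equation}\label{fourier}
\sum_{v\in v_0+\Lambda}s^{\beta(v)}\,e^{2\pi i\,v\cdot z'}\,\theta_v(s,z''),
\end{equation}
where $v_0\in\Lambda_\QQ$ and $\beta$ is a positive definite quadratic form. Each
$\theta_v$ is holomorphic at $s=0$, and $\theta_v(0,z'')$ is an equation of
Riemann's theta divisor in $\Pic^{24}C$, centered at a point $L_v$. By the
preceding two steps,
$$
L_v=\tfrac12K_C\pm\tfrac12(b-b')\pm v|_C\quad\mbox{in }\Pic C\otimes\QQ .
$$
The sum of the first two terms is $h+b$ or $h+b'$.

Now let $A$ vary, keeping the other data fixed. The lattice $\Lambda$ is
constant, and $L_v$ is determined by $\Theta$, $\nu$ and $v$. So $L_v$ is a
single-valued holomorphic section of the relative Picard variety. A multiple of it
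is algebraic, so it is a line bundle on the generic curve $\mathbf C$ of the
family. The total space of these curves consists of the $16$ sections $b+b'$ and
of an affine bundle over $D\setminus E$. The curves over points of codimension
$1$ have at most one node, and are therefore irreducible by the Hodge index
theorem. Hence
$$
\Pic\mathbf C=(\Pic D\oplus\ZZ^{16})/(h-b-b').
$$
Both this group and its quotient by $\Pic D$ are torsion free. It follows that
$v\in\Lambda$, and that $L_0$ is exactly $h+b$ or $h+b'$. So \eqref{fourier}
converges to $\theta_0(0,z'')$.

The bundles $h+b$ and $h+b'=2h-b$ are Serre dual. By \eqref{b}, a section of
$H^0(C,2h)=H^0(D,2h)$ vanishing on $b$ vanishes on $E$, and so is $\ell$ times a
linear form. Thus $h^0(L_0)=5$. By the Riemann--Kempf theorem (\cite{ACGH},
Chapter VI), the leading form of $\theta_0(0,z'')$ is a reduced quintic.
\end{proof}

\begin{corollary}\label{cone}
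Let $V=\{\det M+\ell A=0\}$ be any smooth quartic such that $\ell:R_2\to R_3$ is
injective. Then $\Theta$ has multiplicity $5$ at $\nu$, and its tangent cone is
defined by $P_\ell$.
\end{corollary}

\begin{proof}
Lemma \ref{upper} shows that $m=5$ in Proposition \ref{lower}. It also excludes
$z(\ell^3)^5$, since a reduced quintic is not a limit of fifth powers. The terms
of degree less than $5$ vanish on all of $\Af^0$. Finally, $P_\ell$ is nonzero on
$R_3^*$, because the $15$ entries of its matrix are linearly independent.
\end{proof}

\section{A Noether--Lefschetz divisor}\label{NL}

Call $\ell\in\PP(U)$ \emph{determinantal} for $V$ if the restriction of $F$ to
$\{\ell=0\}$ is the determinant of a $4\times4$ matrix of linear forms. We write
$S_\ell=V\cap\{\ell=0\}$. The closure of the set of such determinants is a
hypersurface $\mathfrak D$ of degree $320112$ in the space of quartic surfaces.
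This was proved by Leal, Lozano Huerta and Vite \cite{LLV}; the number is also
given by the Noether--Lefschetz series of \cite{MP}. The equation of
$\mathfrak D$ is an $SL_4$-invariant, and its value on $S_\ell$ is a form of the
same degree $320112$ in $\ell$. This form is nonzero, since $\Pic S_\ell=\ZZ h$ for
very general $\ell$ by the Noether--Lefschetz theorem. Let
$\mathfrak D_V\subset\PP(U)$ be its divisor.

\begin{lemma}\label{det}
The general point $\ell$ of any component $K$ of $\mathfrak D_V$ is
determinantal.
\end{lemma}

\begin{proof}
Either $S_\ell$ is smooth, or $K$ is the dual variety $V^\vee$ and $S_\ell$ has one
node. By specialization, the minimal resolution of $S_\ell$ carries a class
$\kappa$ with $\kappa\cdot h=6$ and $\kappa^2=4$. In the nodal case we may assume,
after a reflection, that $\kappa$ has nonnegative degree on the exceptional
curve. The classes $\kappa-h$ and $2h-\kappa$ have degree $2$ and square $-4$.
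Suppose that neither is effective. By Riemann--Roch, the direct image
$\mathcal F$ of $\kappa$ on $\PP^3$ then satisfies
$H^*(\mathcal F(-1))=H^*(\mathcal F(-2))=0$. Such a sheaf is the cokernel of a
linear $4\times4$ matrix (\cite{ES}, Proposition 2.1), whose determinant defines
$S_\ell$.

If $S_\ell$ is smooth, an effective divisor of degree $2$ and square $-4$ is a
pair of skew lines, and these span the hyperplane. The lines of $V$ form a family
of dimension at most $1$, because they do not cover $V$ and $V$ contains no
plane. So such hyperplanes depend on at most $2$ parameters, whereas $\dim K=3$.

If $K=V^\vee$, it is enough to see that $S_\ell$ contains no line or conic. The
hyperplanes containing a line or a conic of $V$ form a proper closed subset of
$\PP(U)$, every component of which is covered by lines. But $V^\vee$ is not
covered by lines. Indeed, the Gauss map $V\to V^\vee$ is a birational morphism
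given by cubics, so a curve through a general point of $V^\vee$ has degree
divisible by $3$.
\end{proof}

For special $V$ the divisor $\mathfrak D_V$ might be far from reduced, so we have
to bound its multiplicities.

\begin{proposition}\label{four}
For every smooth quartic $V$, the support of $\mathfrak D_V$ has degree at
least $4$.
\end{proposition}

\begin{proof}
As $\deg V^\vee=108$, we may assume that $V^\vee$ is not a component. We will show
that each component $K$ has multiplicity at most $98304$. This suffices, because
$3\cdot98304<320112$.

Let $\ell\in K$ be very general and put $S=S_\ell$. Let $L$ be the lattice of the
classes $x-\frac14(x\cdot h)h$, where $x\in\Pic S$ has even degree, with the
opposite of the intersection form. It is integral and positive definite; let $n$
be its rank. For $d\in L$, consider the period
$$
\varpi_d(\ell)=\int_{{\rm tube}(d)}\frac1\ell\,\Res\frac\Omega F ,
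$$
a holomorphic function near $\ell\in U$ which vanishes on $K$. Near $S$, the
hypersurface $\mathfrak D$ is contained in the union of the Hodge loci of the
classes $d=\kappa-\frac32h$, which have norm $5$. So the multiplicity of $K$ is at
most
\begin{equation}\label{sum}
\sum_{\pm d\in L,\ d^2=5}\operatorname{ord}_K\varpi_d .
\end{equation}

\emph{The sum has at most $2^{n-1}$ terms.} A vector of norm $2$ in $L$ would be a
$(-2)$-class orthogonal to $h$. A vector of norm $1$ would give a class of
degree $2$ and square $0$. Neither exists on a smooth quartic surface. If
$d\ne\pm d'$ have norm $5$ and are congruent modulo $2L$, then $\frac12(d\pm d')$
are nonzero vectors of $L$ whose norms add up to $5$, which is impossible. So the
pairs $\pm d$ inject into the classes of odd norm in $L/2L$. The same bound
applies to any sublattice of $L$.

\emph{Each term is at most $2$.} A cubic $c\in\Sym^3U$ defines a differential
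operator $c(\partial)$ on $U$, and $c(\partial)\varpi_d$ is the integral of
$-6c\,\ell^{-4}\Res(\Omega/F)$. If $c=\partial_pF$ with $\ell(p)=0$, this form is
exact: in affine coordinates with $\ell=1$ and $\partial_p=\partial/\partial x_1$,
it is a constant times $dx_2\wedge dx_3\wedge dx_4$. Hence
$$
\bigl((\partial_pF)(\partial)\varpi_d\bigr)(\ell)=0\quad\mbox{whenever }\ell(p)=0 .
$$
Suppose that $\operatorname{ord}_K\varpi_d\ge3$, and let $p_0\in\ker\ell$ be a
conormal vector to the cone over $K$ at $\ell$. The lowest order term of this
equation along $K$ gives $(\partial_pF)(p_0)=0$ for all $p\in\ker\ell$. Then $p_0$
is a singular point of $S$, a contradiction.

\emph{The rank of $L$.} Write $F=f+\ell f_3+\cdots$, and let $R^S$ be the Jacobian
ring of $f$, whose socle has degree $8$. By Lemma \ref{polar}, $f_3\ne0$ in
$R^S_3$. The differential of the period map of the surfaces $S_\ell$ is the
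multiplication
$$
\mu:T_\ell\PP(U)=R^S_1\xrightarrow{\ f_3\ }R^S_4\simeq H^{1,1}(S)_{\rm prim}
\simeq\CC^{19}.
$$
For independent $x,y\in R_1^S$, the ring $R^S/(x,y)$ is a quotient of a complete
intersection of two binary cubics, so it vanishes in degree $5$. If $xf_3=yf_3=0$,
then $f_3R^S_5=0$, and $f_3=0$ by duality. Therefore $\dim\ker\mu\le1$.

The space $\mu(T_\ell K)$ has dimension at least $2$ and is orthogonal to $L$, so
$n\le17$. If $n\le16$, then \eqref{sum} is at most $2\cdot2^{15}$. If $n=17$, the
image of $\mu$ is not orthogonal to $L$, since it has dimension at least $3$. The
$d$ with $\operatorname{ord}_K\varpi_d=2$ are orthogonal to this image, so they
lie in a sublattice of rank at most $16$. In this case \eqref{sum} is at most
$2^{16}+2^{15}=98304$.
\end{proof}

\section{Torelli theorem}\label{TT}

We need one fact on cubic forms, which we identify with symmetric trilinear
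forms.

\begin{lemma}\label{plethysm}
Let $Y$ be a cubic form on $\Sym^3U$ such that
\begin{equation}\label{rel}
Y(\ell x^2,\ell y^2,\ell Q)=Y(\ell xy,\ell xy,\ell Q)
\end{equation}
for all $\ell,x,y\in U$ and $Q\in\langle x^2,xy,y^2\rangle$. Then $Y$ factors
through the multiplication $\Sym^3(\Sym^3U)\to\Sym^9U$.
\end{lemma}

\begin{proof}
Put $Q=\alpha x^2+\beta xy+\gamma y^2$. Condition \eqref{rel} says that the value
of $Y$ at $\ell Q$, as a polynomial in $\alpha,\beta,\gamma$, is a linear
combination of the coefficients of the binary sextic $Q^3$. The forms satisfying
it make up a subrepresentation of
$$
\Sym^3(\Sym^3U^*)=S_{(9)}\oplus S_{(7,2)}\oplus S_{(6,3)}\oplus S_{(5,2,2)}
\oplus S_{(4,4,1)} ,
$$
and we have to exclude the last four summands.

The last two contain the coefficients of the Hessian and of the Cayleyan of a
ternary cubic. These vanish on cubics in two variables, and so on $\ell Q$ when
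$Q$ is a square. They do not all vanish on a triangle $\ell xy$. But a
combination of the coefficients of $Q^3$ which vanishes on all squares is zero.

The summands $S_{(7,2)}$ and $S_{(6,3)}$ contain the functions
$c_0(c_0c_2-c_1^2)$ and $c_0^2c_3-3c_0c_1c_2+2c_1^3$ of a binary cubic
$c_0x^3+3c_1x^2y+3c_2xy^2+c_3y^3$. Their values at $xQ$ are proportional to
$3\alpha^2\gamma-\alpha\beta^2$ and $9\alpha\beta\gamma-2\beta^3$. The coefficients
of $Q^3$ involving these monomials are $3\alpha^2\gamma+3\alpha\beta^2$ and
$6\alpha\beta\gamma+\beta^3$. So these summands are excluded too.
\end{proof}

\begin{theorem}
Let $V,V'\subset\PP^4$ be smooth complex quartic threefolds. If $J(V)$ and
$J(V')$ are isomorphic as principally polarized abelian varieties, then $V$ and
$V'$ are projectively equivalent.
\end{theorem}

\begin{proof}
The isomorphism identifies $R_3$ with $R'_3$, and the two theta divisors up to
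translation. We may thus regard the forms $Y_t$, $t\in U$, as cubic forms on
$\Sym^3U'$.

Let $\ell\in U'$ be a general point of a component of $\mathfrak D_{V'}$. By
Lemmas \ref{polar} and \ref{det}, $\ell$ is determinantal and the subspace
$\ell R'_2\subset R_3$ has dimension $15$. By Corollary \ref{cone}, $P_\ell$
defines a tangent cone of $\Theta$. Let $x,y\in U'$ be independent. There is a
point $z\in R_3^*$ at which the symmetric form $(u,u')\mapsto z(\ell uu')$ has
kernel $\langle x,y\rangle$. The leading form of $P_\ell$ there is a multiple of
$$
(\ell x^2)(\ell y^2)-(\ell xy)^2\in\Sym^2R_3 .
$$

We claim that $\ell x^2,\ell xy,\ell y^2$ are independent modulo $tR_2$ for general
$t,x,y$. We use Green's hyperplane restriction theorem \cite{G}: if a space of
forms of degree $d$ has codimension $\sum\binom{k_i}i$, where
$k_d>k_{d-1}>\cdots$, then its restriction to a general hyperplane has
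codimension at most $\sum\binom{k_i-1}i$. The preimage of $\ell R_2'$ in $\Sym^3U$
has codimension $15=\binom53+\binom32+\binom21$. So for general $t$,
$$
\dim R_3/(\ell R'_2+tR_2)\le\tbinom43+\tbinom22+\tbinom11=6 ,
$$
and the map $\ell:\Sym^2U'\to R_3/tR_2$ has rank at least $9$. The image of its
transpose is a space of quadratic forms on $U'$ of codimension at most
$6=\binom42$. After one, two and three general restrictions, the codimension is at
most $3$, $1$ and $0$. So the map is injective on $\Sym^2\langle x,y\rangle$ for
general $x,y$, as claimed.

Corollary \ref{quadric}, applied to $V$, now shows that $Y_t$ satisfies
\eqref{rel} for this $\ell$ and general $t,x,y$, and hence for all $t,x,y$. The
difference of the two sides of \eqref{rel} is a cubic polynomial in $\ell$, and it
vanishes on the support of $\mathfrak D_{V'}$. By Proposition \ref{four} it is
identically zero.

By Lemma \ref{plethysm}, each $Y_t$ comes from a linear form on $\Sym^9U'$. This
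form vanishes on $I'_9=I'_3\cdot\Sym^6U'$, so it is an element of
$(R'_9)^*\simeq U'$. In other words $Y_t=Y'_{t'}$ for some $t'\in U'$. The theorem
follows from Lemma \ref{donagi}.
\end{proof}

\end{document}
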